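\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\code}{\mathcal{C}}
\newcommand{\types}{\mathcal{T}}
\newcommand{\lst}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SSEH}{\textsc{sseh}}

\title{Small-Set Expanders with Polynomially Many Large Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many large eigenvalues a \emph{small-set expander} can have. We show
that for every $\eps>0$ there are $N$-vertex graphs with $N^{c}$ eigenvalues at
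least $1-\eps$, in which every set of at most $\delta N$ vertices has expansion at
least $1-\eps$. Here $c,\delta>0$ depend only on $\eps$. The previous best count,
given by the short code, was $\exp((\log N)^{\alpha})$ with $\alpha<1$. Arora,
Barak and Steurer proved that the count cannot exceed $N^{O(\eps)}$.

Graphs of this kind are needed for the Small Set Expansion Hypothesis to hold,
unless satisfiability has subexponential algorithms. Ours can be built
deterministically in polynomial time, and they can be made to have constant
degree. The main tool is a dimension-free hypercontractive inequality for the
light words of a list-decodable linear code.
\end{abstract}

\section{Introduction}

Much of what we know about the limits of approximation is conditional. Minimum
Maximal Matching is a good example. Dudycz, Lewandowski and
Marcinkowski~\cite{DLM} derived the optimal hardness factor $2$ in general graphs
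from the Unique Games Conjecture. For their best bound in bipartite graphs they
needed more: either the \emph{Small Set Expansion Hypothesis} (\SSEH{}) or a
strong variant of the conjecture. The later tight bound for bipartite
graphs~\cite{DMM} makes the same assumptions. A proof of the Unique Games
Conjecture has now been announced~\cite{OpenAI}. We know of none for \SSEH{}, which
remains a working assumption~\cite{HH,LWWY}.

Here we settle a question about graphs on which this hypothesis depends. In a
regular graph, the \emph{expansion} $\Phi(S)$ of a nonempty set $S$ is the
probability that one step of the random walk, started at a uniform vertex of $S$,
leaves $S$. Informally, a small-set expander is a graph in which all small sets have
expansion close to $1$. Its transition matrix may still have eigenvalues close to
$1$. The question is whether it can have polynomially many of them.

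\subsection{Related Work}

The problem goes back to Arora, Barak and Steurer~\cite{ABS} in 2010. They proved
that if all sets of at most $\delta N$ vertices have expansion at least $\frac12$,
and $N$ is large, then at most $N^{O(\eps)}$ eigenvalues exceed $1-\eps$. This
bound is the core of their subexponential algorithms for Small Set Expansion and
Unique Games. The best example at the time was the noisy hypercube, with
polylogarithmically many large eigenvalues.

Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer~\cite{Short} improved on
it with the \emph{short code}, a graph built from Reed--Muller codes. It has
$\exp((\log N)^{\alpha})$ eigenvalues above $1-\eps$, for a small
$\alpha=\alpha(\eps)>0$. To our knowledge no construction has reached
$N^{\Omega(1)}$. Gopalan, Vadhan and Zhou~\cite{GVZ} showed that Cayley graphs
whose spectrum imitates that of the noisy hypercube are equivalent to locally
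testable codes. Progress on that route therefore requires better codes of this
kind.

Two other lines of work are close to ours. Codes with exponentially many light
words~\cite{ABV} give abelian Cayley graphs with large eigenvalue
multiplicity~\cite{DJRVZ}, which by itself does not imply small-set expansion.
Samorodnitsky~\cite{Sam} bounded norms of noisy functions in terms of random
erasures. Our inequality also turns a property of erasures into a bound on norms,
but its constant has to be independent of the block length.

\subsection{Small Set Expansion Hypothesis}

The hypothesis is due to Raghavendra and Steurer~\cite{RS}. It says that for every
$\eta>0$ there is $\delta>0$ for which it is NP-hard to tell regular graphs having
a set of $\delta N$ vertices with expansion at most $\eta$ from those in which all
sets of this size have expansion at least $1-\eta$. It reaches matching problems
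through the hardness of Balanced Biclique~\cite{Man}.

A set with small expansion is close to the span of the top eigenvectors, and this
span can be searched in time exponential in its dimension~\cite{Kolla,ABS}. If
small-set expanders always had $N^{o(1)}$ large eigenvalues, the search would
decide the problem in time $\exp(N^{o(1)})$. Then \SSEH{} would contradict the
Exponential Time Hypothesis. Our main result closes this route to a refutation.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there are $c,\delta>0$ and an infinite family of regular
graphs such that each $N$-vertex graph in the family
\begin{itemize}
\item has at least $N^{c}$ eigenvalues that are at least $1-\eps$, and
\item satisfies $\Phi(S)\geqslant 1-\eps$ for every nonempty $S$ with
$|S|\leqslant\delta N$.
\end{itemize}
The graphs are Cayley graphs of groups $\F_2^d$ and have degree polylogarithmic in
$N$. They can be constructed deterministically in time polynomial in $N$.
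\end{theorem}

The theorem is unconditional, and it shows that the polynomial form of the upper
bound in~\cite{ABS} is correct. It does not prove \SSEH{}, and it gives no new
hardness of approximation.

We use no local testability. Our graph is a quotient of the hypercube by the dual
of a code with a small constant fraction of parity checks. The difficulty is to
prove that small sets expand in it. For this we establish an inequality that holds
for all codes with the following property. We identify vectors of $\F_2^n$ with
their supports and write $\chi_y(x)=(-1)^{x\cdot y}$.

\begin{definition}
A linear code $\code\subseteq\F_2^n$ is \emph{$(u,e,K)$-decodable} if for every
$U\subseteq[n]$ with $|U|\leqslant un$, at most $K$ codewords $y$ satisfy
$|y\setminus U|\leqslant en$.
\end{definition}

This is list decodability from $un$ erasures and $en$ errors, around the zero word.

\begin{theorem}\label{thm:hyper}
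For every integer $L\geqslant1$ there are constants $Q$ and $C$ with the following
property. Let $1/\tau$ be a positive integer and let $\code\subseteq\F_2^n$ be a
$(2^QL\tau,\,2\tau,\,K)$-decodable code. Then every real linear combination $f$ of
the characters $\chi_y$ with $y\in\code$ and $|y|\leqslant L\tau n/2$ satisfies
\[
\|f\|_4^2\leqslant(2K)^{C}\,\|f\|_2^2 .
\]
\end{theorem}

The degree of $f$ may be linear in $n$, where Bonami's inequality~\cite{Bonami}
gives only an exponential constant. As in Bourgain's construction of $\Lambda(p)$
sets~\cite{Bourgain}, the constant becomes bounded because the characters have been
thinned out. Unlike there, the thinning has to be done by a subgroup.

\subsection{Obtaining a Stronger Result}

The growing degree in Theorem~\ref{thm:main} is not essential. If we give up the
group structure, the zig-zag product of Reingold, Vadhan and Wigderson~\cite{RVW}
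removes it.

\begin{theorem}\label{thm:degree}
For every $\eps\in(0,1)$ there is an infinite family of regular graphs with both
properties listed in Theorem~\ref{thm:main}, whose degree depends only on $\eps$.
These graphs can also be constructed deterministically in polynomial time.
\end{theorem}

\section{Revisiting the Quotients of the Hypercube}

Quotients of the hypercube by codes were used by Khot and Naor~\cite{KN} for metric
embeddings, and the short code~\cite{Short} has a closely related form. This
section describes the version we need.

\subsection{The Graph of a Code}

Fix a linear code $\code\subseteq\F_2^n$ and a positive integer $T$. The graph
$G(\code,T)$ has vertex set $V=\F_2^n/\code^{\perp}$, so $|V|=|\code|$. One step of
its random walk adds the vector
\[
b_1e_{i_1}+\dots+b_Te_{i_T},
\]
where the pairs $(i_s,b_s)\in[n]\times\F_2$ are independent and uniform. This is a
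Cayley graph of degree $(2n)^T$.

\begin{lemma}\label{lem:spectrum}
The characters $\chi_y$ with $y\in\code$ form an orthonormal eigenbasis of
$G(\code,T)$. The eigenvalue of $\chi_y$ is $(1-|y|/n)^T$.
\end{lemma}
\begin{proof}
The function $\chi_y$ is constant on the cosets of $\code^\perp$ exactly when
$y\in\code$, so these functions are the characters of $V$. The eigenvalue of a
character is its expectation on one step, and $\E\,\chi_y(be_i)=1-|y|/n$.
\end{proof}

In our application $T$ is a constant of order $\eps/\tau$. The large eigenvalues
then come from words of weight about $\tau n$, and words of weight above $L\tau n$
are negligible, where $L$ depends only on $\eps$. The whole cube has
$2^{\Theta(\tau\log(1/\tau)n)}$ words of the first kind. On the other hand,
Bonami's constant for degree $L\tau n$ is only $2^{O(L\tau n)}$. For small $\tau$
the first exponent is much larger than the second. We spend a part of the
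difference on parity checks.

\subsection{Notation}

Graphs may have loops and parallel edges, and we identify a graph with its
transition matrix. Norms and inner products of functions refer to the uniform
probability measure. A function on $V$ has the same norms as its lift to $\F_2^n$.
Logarithms are binary, $\ln$ is the natural logarithm, and $H_2$ is the binary
entropy function. Throughout, $1/\tau$ is an integer.

\section{Codes with Many Light Words}

We need a code that is decodable and still has exponentially many light words.

\begin{lemma}\label{lem:code}
Let $u_0\geqslant1$. For every sufficiently small $\tau$ there are $K$ and $c>0$
such that the following holds. For every large $n$ divisible by $1/\tau$, one can
construct in time $2^{O(n)}$ a $(u_0\tau,2\tau,K)$-decodable code
$\code\subseteq\F_2^n$ with $|\code|\geqslant2^{n/2}$ that has at least $2^{cn}$
words of weight at most $16\tau n$.
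\end{lemma}

Together with Theorem~\ref{thm:hyper}, this lemma yields the main result. The step
from hypercontractivity to expansion is standard; see~\cite{Short,BBHKSZ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=\lceil(64/\eps)\ln(2/\eps)\rceil$ and take $Q,C$ from
Theorem~\ref{thm:hyper}. Apply Lemma~\ref{lem:code} with $u_0=2^QL$ and a
sufficiently small $\tau\leqslant\eps/32$. Put $T=\lfloor\eps/(16\tau)\rfloor$, so
that $T\geqslant\eps/(32\tau)$, and let $G=G(\code,T)$. The number of vertices
satisfies $2^{n/2}\leqslant N\leqslant2^n$. This gives the claims about the degree
and the running time.

Every codeword of weight at most $16\tau n$ has eigenvalue at least
$1-16\tau T\geqslant1-\eps$. There are at least $2^{cn}\geqslant N^c$ such words.

Every codeword of weight above $L\tau n/2$ has eigenvalue at most
$\exp(-L\tau T/2)\leqslant\eps/2$. Let $P$ be the orthogonal projection onto the
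span of the remaining characters, and let $M=(2K)^C$. Take any
$\varphi\colon V\to[0,1]$ with mean $\mu$. By H\"older's inequality and
Theorem~\ref{thm:hyper},
\[
\|P\varphi\|_2^2=\langle P\varphi,\varphi\rangle
\leqslant\|P\varphi\|_4\|\varphi\|_{4/3}
\leqslant\sqrt M\,\|P\varphi\|_2\,\mu^{3/4}.
\]
Hence $\|P\varphi\|_2^2\leqslant M\mu^{3/2}$. For
$\mu\leqslant\delta=(\eps/(2M))^2$ we get
\begin{equation}\label{eq:stay}
\langle\varphi,G\varphi\rangle
\leqslant\|P\varphi\|_2^2+\frac\eps2\|\varphi\|_2^2
\leqslant M\mu^{3/2}+\frac\eps2\mu\leqslant\eps\mu .
\end{equation}
When $\varphi$ is the indicator of $S$, the left side equals $(1-\Phi(S))\mu$.
\end{proof}

The light words in Lemma~\ref{lem:code} come from the pigeonhole principle, as in
constructions of locally dense codes~\cite{DMS}.

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Let $\theta=H_2(2\tau)$. As $\tau\to0$ we have $\theta/\tau\to\infty$ and
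$H_2(8\tau)/\theta\to4$. So for small $\tau$,
\[
u_0\tau\leqslant\theta\leqslant\tfrac1{10}
\qquad\text{and}\qquad
H_2(8\tau)\geqslant\tfrac72\theta .
\]
Put $j=\lfloor1/\theta\rfloor+1$. An \emph{obstruction} is a tuple
$(U,y_1,\dots,y_j)$ in which $|U|\leqslant u_0\tau n$, the vectors $y_i$ are
linearly independent, and $|y_i\setminus U|\leqslant2\tau n$ for all $i$. Given
$U$, there are at most $2^{2\theta n}$ choices of each $y_i$. The number of
obstructions is therefore at most $2^{n+2\theta jn}<2^{3\theta jn}$.

We choose $r=\lceil3\theta n\rceil$ parity checks one at a time. An obstruction
\emph{survives} as long as its vectors satisfy all the chosen checks. A uniformly
random check lets it survive with probability $2^{-j}$. By trying all $2^n$ checks,
we can thus find one that keeps at most a $2^{-j}$ fraction of the current
survivors. After $r$ rounds no obstruction is left. Let $\code$ be the code defined
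by these checks. For each $U$ with $|U|\leqslant u_0\tau n$, the codewords with
$|y\setminus U|\leqslant2\tau n$ span a space of dimension less than $j$. So
$\code$ is $(u_0\tau,2\tau,2^j)$-decodable. Also
$|\code|\geqslant2^{n-r}\geqslant2^{n/2}$.

At least $2^{H_2(8\tau)n}/(n+1)$ vectors have weight at most $8\tau n$, and $\code$
has at most $2^{3\theta n+1}$ cosets. For large $n$, some coset contains at least
$2^{\theta n/3}$ of these vectors. Subtracting one of them from each gives as many
codewords of weight at most $16\tau n$. We take $c=\theta/3$.
\end{proof}

\section{Towards Hypercontractivity: Covering a Codeword}\label{sec:cover}

If three codewords sum to zero, then each is contained in the union of the other
two. In this section we show that two light sets covering a random codeword must,
between them, carry almost all the information about it.

We measure information pointwise. For discrete random variables $V$ and $W$, let
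$h(V\mid W)$ be the random variable that takes the value
$-\log\Pr[V=v\mid W=w]$ when $V=v$ and $W=w$. Without a condition we write $h(V)$.
These quantities are nonnegative and obey the chain rule
$h(V,V'\mid W)=h(V\mid W)+h(V'\mid V,W)$ at every outcome. We also write
$i(V;W)=h(V)+h(W)-h(V,W)$. Two other familiar properties of entropy hold with high
probability.

\begin{observation}\label{obs:pointwise}
Let $t>0$.
\begin{enumerate}
\item[(a)] $\Pr[h(V\mid W,W')>h(V\mid W)+t]\leqslant2^{-t}$.
\item[(b)] If $\lst$ is a finite set determined by $W$, then
$\Pr[V\in\lst\text{ and }h(V\mid W)>\log|\lst|+t]\leqslant2^{-t}$.
\end{enumerate}
\end{observation}
\begin{proof}
The expectation of $2^{h(V\mid W,W')-h(V\mid W)}$ is at most
$\sum_{v,w,w'}\Pr[w,w']\Pr[v\mid w]=1$, so (a) is Markov's inequality. For (b), fix
$W$. The event consists of at most $|\lst|$ values of $V$, each of conditional
probability below $2^{-t}/|\lst|$.
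\end{proof}

\begin{lemma}\label{lem:cover}
For every integer $L\geqslant1$ there are constants $Q$ and $C$ with the following
property. Let $\code\subseteq\F_2^n$ be $(2^QL\tau,2\tau,K)$-decodable. Let $X,Y,Z$
be jointly distributed subsets of $[n]$ of size at most $L\tau n$, and let $\Delta$
be a real number. Suppose that with probability one
\[
Y\in\code,\qquad Y\subseteq X\cup Z,\qquad
h(Y\mid X)+h(Y\mid Z)-h(Y)\geqslant\Delta .
\]
Then $\Delta\leqslant C\log(2K)$.
\end{lemma}

Here is the idea. Resample $X$ and $Z$ independently given $Y$. If they still cover
$Y$, decodability leaves at most $K$ candidates for $Y$, and the bound follows
quickly. In general a part of $Y$ is missed and a part is covered twice. We compare
these two parts on a random sample of coordinates. The sample is just large enough
to recover $Y$, so the error of the comparison is a small fraction of the missing
information. We then split the missed part into cells so small that each is
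determined by the rest of $Y$. This redundancy outweighs the error.

\subsection{Proving Lemma~\ref{lem:cover}}

We may assume that $\Delta\geqslant0$. The value of $Q$ will be chosen at the end.
All other constants depend only on $L$; in particular they do not depend on $Q$.

\subsubsection{Copies and Cells}

Let $R=2^L$. Draw $Y$, and then draw $R$ pairs $(X_j,Z_j)$ independently from the
law of $(X,Z)$ given $Y$. We call these $2R+1$ random variables \emph{the sets}.
Put
\[
D_{jk}=h(Y\mid X_j)+h(Y\mid Z_k)-h(Y).
\]
By assumption,
\begin{equation}\label{eq:cross}
D_{jk}+D_{kj}=D_{jj}+D_{kk}\geqslant2\Delta .
\end{equation}
For $j\neq k$, the sets $X_j$ and $Z_k$ are independent given $Y$. This means that
$h(X_j,Y,Z_k)=h(X_j,Y)+h(Y,Z_k)-h(Y)$, which rearranges to
\begin{equation}\label{eq:markov}
D_{jk}=h(Y\mid X_j,Z_k)-i(X_j;Z_k).
\end{equation}

The \emph{type} of a coordinate of $Y$ is the vector in $\types=\{0,1\}^R$ whose
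$j$-th entry is $1$ exactly when the coordinate lies in $X_j$. For
$A\subseteq\types$, let $\bar A=\types\setminus A$ and let $Y_A$ be the set of
coordinates of $Y$ with type in $A$. Let $A_j$ be the set of types with $j$-th
entry $1$. Since $Y\subseteq X_j\cup Z_j$, we have
\[
Y_{A_j}\subseteq X_j\qquad\text{and}\qquad Y_{\bar A_j}\subseteq Z_j .
\]
For $J\subseteq[R]$, a \emph{$J$-cell} is the set of all types with prescribed
entries on $J$. It is \emph{mixed} if these entries are not all equal.

\begin{observation}\label{obs:cells}
For every outcome of the sets there is $J\subseteq[R]$ with $|J|\geqslant2$ such
that $|Y_B|\leqslant\tau n$ for every mixed $J$-cell $B$.
\end{observation}
\begin{proof}
Start with $J=[R]$. If a mixed cell $B$ has $|Y_B|>\tau n$, keep only the indices
of $J$ on which $B$ takes its more frequent value, breaking ties arbitrarily. At
least half of $J$ is kept. The number of coordinates of $Y$ whose type is constant
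on $J$ grows by more than $\tau n$. As $|Y|\leqslant L\tau n$, this happens at most
$L-1$ times, and at the end $|J|\geqslant R/2^{L-1}=2$.
\end{proof}

We fix one such $J$ for each outcome of the sets, and define
\[
\Gamma=\max\{h(Y\mid X_j,Z_k)\ :\ j,k\in J,\ j\neq k\}.
\]

\subsubsection{Decoding from a Sample}

Let $\omega_1,\omega_2,\dots$ be uniform elements of $[n]$, independent of each
other and of the sets. At \emph{level} $m\geqslant1$ we use the first $m/\tau$ of
them, which we call the \emph{samples}. For $A\subseteq\types$ we observe
\[
O_A=\big\{(s,\text{type of }\omega_s)\ :\ s\leqslant m/\tau,\ \omega_s\in Y_A\big\}.
\]
The pair $(O_A,O_B)$ and the variable $O_{A\cup B}$ determine each other. At level
$m$, every $h$ and $i$ is also conditioned on the samples. This does not change any
expression that involves only the sets.

For $j\neq k$ and $E\subseteq\types$ we now define a list $\lst_{jk}(E)$ of
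codewords. The construction is in the spirit of fingerprints in the container
method~\cite{KW} and of spread families~\cite{ALWZ}. Let $\nu$ be the law of $Y$
given the observed values of $X_j$ and $Z_k$. Let $v_1,\dots,v_p$ be the samples
that lie in $Y_E$, in order. For $0\leqslant q\leqslant p$, let $\nu_q$ be $\nu$
conditioned on the word containing $v_1,\dots,v_q$, and put
\[
U_q=\Big\{v\in[n]\ :\ \Pr_{y\sim\nu_q}[v\in y]\geqslant2^{-Q}\Big\}.
\]
The list $\lst_{jk}(E)$ consists of all $y\in\code$ such that
$|y\setminus U_q|\leqslant2\tau n$ for some $q$. It is determined by $X_j$, $Z_k$,
$O_E$ and the samples. Words drawn from $\nu_q$ have weight at most $L\tau n$, so
$|U_q|\leqslant2^QL\tau n$. Decodability now gives
\begin{equation}\label{eq:list}
|\lst_{jk}(E)|\leqslant(p+1)K .
\end{equation}

\begin{lemma}\label{lem:decode}
Fix an outcome of the sets. Suppose that $|Y\setminus Y_E|\leqslant\tau n$ and
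$m\geqslant2h(Y\mid X_j,Z_k)/Q$. Then $Y\in\lst_{jk}(E)$ at level $m$ with
probability at least $1-e^{-m/8}$ over the samples.
\end{lemma}
\begin{proof}
Reveal the samples one by one, and let $q$ count those found in $Y_E$ so far. If at
some moment $|Y_E\setminus U_q|\leqslant\tau n$, then
$|Y\setminus U_q|\leqslant2\tau n$ and $Y$ is in the list. In that case we call all
later samples \emph{successful}. Until then, a sample is successful if it lies in
$Y_E\setminus U_q$. Each sample is successful with conditional probability at least
$\tau$. The number of successes thus dominates a binomial variable with mean $m$,
and by Chernoff's bound it exceeds $m/2$ with probability at least $1-e^{-m/8}$.

Suppose that $Y$ is not in the list. Then each success multiplies the probability
$\Pr_{y\sim\nu}[v_1,\dots,v_q\in y]$ by less than $2^{-Q}$, and no other sample
increases it. This probability never drops below
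$\nu(Y)=2^{-h(Y\mid X_j,Z_k)}$. So there are at most
$h(Y\mid X_j,Z_k)/Q\leqslant m/2$ successes.
\end{proof}

\subsubsection{A Typical Outcome}

For a constant $\kappa$, consider the following statements at level $m$.
\begin{enumerate}
\item[(T1)] Each of the sets contains at most $(2L+\kappa)m$ samples, counted with
repetitions.
\item[(T2)] We have $h(V\mid W,W')\leqslant h(V\mid W)+\kappa m$ for all tuples
$V,W,W'$ formed from the sets and the variables $O_A$.
\item[(T3)] For all $j,k$, each of
\[
h(O_{A_j}\mid X_j),\qquad h(O_{\bar A_k}\mid Z_k),\qquad
h(O_{A_j\cup\bar A_k}\mid X_j,Z_k)
\]
is at most $(R+1)a+\kappa m$, where $a$ is the number of samples in
$X_j$, $Z_k$ and $X_j\cup Z_k$, respectively.
\item[(T4)] For all $j\neq k$ and all $E$, if $Y\in\lst_{jk}(E)$ then
$h(Y\mid X_j,Z_k,O_E)\leqslant\log|\lst_{jk}(E)|+\kappa m$.
\end{enumerate}
Each single instance of these statements fails with probability at most
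$2^{-\kappa m}$. For (T1), the number $a$ of samples in a set satisfies
$\E\,2^{a}\leqslant(1+L\tau)^{m/\tau}\leqslant2^{2Lm}$, and we apply Markov's
inequality. Statements (T2) and (T4) are the two parts of
Observation~\ref{obs:pointwise}. For (T3) we use part (b) again. Only the $a$
samples in the conditioning sets can occur in the observation, and each has at most
$2^R+1$ possible states.

The number of instances at each level depends only on $L$. Hence we can choose
$\kappa=\kappa(L)$ so that (T1)--(T4) hold at \emph{all} levels simultaneously with
probability greater than $\frac12$.

Next choose an integer $m_0=m_0(L)\geqslant1$ with
$R^2\,2^{|\types|}e^{-m_0/8}\leqslant\frac12$, and select the level
\begin{equation}\label{eq:level}
m=m_0+\lceil2\Gamma/Q\rceil .
\end{equation}
This level is a function of the sets alone. We do not condition on it: the
quantities $h$ at level $m$ are still those defined above. By
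Lemma~\ref{lem:decode} and a union bound, the following holds at this level with
probability at least $\frac12$.
\begin{enumerate}
\item[(T5)] We have $Y\in\lst_{jk}(E)$ for all distinct $j,k\in J$ and all $E$ with
$|Y\setminus Y_E|\leqslant\tau n$.
\end{enumerate}
So there is an outcome at which (T1)--(T5) all hold at the level~\eqref{eq:level}.
We fix it for the rest of the proof, and every $h$ below is a number evaluated at
this outcome. We write $a\lesssim b$ if $a\leqslant b+C'(m+\log K)$ for a constant
$C'$ that depends only on $L$. The number of such inequalities that we add together
will also depend only on $L$.

\subsubsection{Comparing the Two Sides}

For $A\subseteq\types$ let
\[
F(A)=h(O_A)\qquad\text{and}\qquad g(A)=F(A)+F(\bar A)-F(\types).
\]
Then $F(\emptyset)=0$, and $F$ is monotone by the chain rule. Since $O_B$
determines $O_{A\cap B}$, statement (T2) gives
$h(O_A\mid O_B)\lesssim h(O_A\mid O_{A\cap B})$. In other words,
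\begin{equation}\label{eq:submod}
F(A\cup B)+F(A\cap B)\lesssim F(A)+F(B).
\end{equation}
Taking $B=\bar A$ shows that $g(A)\gtrsim0$ for every $A$.
Adding~\eqref{eq:submod} for $A,B$ and for $\bar A,\bar B$ gives
$g(A\cup B)+g(A\cap B)\lesssim g(A)+g(B)$. Therefore
\begin{equation}\label{eq:cut}
g(A\cap B)\lesssim g(A)+g(B).
\end{equation}

Let $j,k\in J$ be distinct. We call $E$ \emph{admissible for $(j,k)$} if
$E\supseteq A_j\cup\bar A_k$ and $|Y\setminus Y_E|\leqslant\tau n$. The set
$\types$ is always admissible.

\begin{lemma}\label{lem:compare}
If $E$ is admissible for $(j,k)$, then
\begin{align}
h(Y\mid X_j,Z_k)&\lesssim F(E)-F(A_j\cup\bar A_k),\label{eq:missed}\\
i(X_j;Z_k)&\gtrsim F(A_j)+F(\bar A_k)-F(A_j\cup\bar A_k).\label{eq:twice}
\end{align}
\end{lemma}
\begin{proof}
Let $O=O_{A_j\cup\bar A_k}$, which is determined by $O_E$. By the chain rule,
\begin{align*}
h(Y\mid X_j,Z_k)&\leqslant h(Y,O_E\mid X_j,Z_k)\\
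&=h(O\mid X_j,Z_k)+h(O_E\mid X_j,Z_k,O)+h(Y\mid X_j,Z_k,O_E).
\end{align*}
The first term is $\lesssim0$ by (T1) and (T3). By (T2), the second is
$\lesssim h(O_E\mid O)=F(E)-F(A_j\cup\bar A_k)$. The third is $\lesssim0$ by (T5),
(T4) and~\eqref{eq:list}, because $p\leqslant(2L+\kappa)m$ by (T1). This
proves~\eqref{eq:missed}.

Now let $V=O_{A_j}$ and $W=O_{\bar A_k}$. The right side of~\eqref{eq:twice} is
$i(V;W)$. Using (T2) twice, we obtain
\begin{align*}
i(V;W)&=h(V)-h(V\mid W)\\
&\lesssim h(V)-h(V\mid W,Z_k)=h(W,Z_k)-h(W,Z_k\mid V)\\
&\lesssim h(W,Z_k)-h(W,Z_k\mid V,X_j)\\
&=h(V,X_j)+h(W,Z_k)-h(V,X_j,W,Z_k)\\
&\leqslant h(V\mid X_j)+h(W\mid Z_k)+i(X_j;Z_k).
\end{align*}
The first two terms in the last line are $\lesssim0$ by (T1) and (T3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $j,k\in J$ be distinct and let $E$ be admissible for $(j,k)$. We
combine~\eqref{eq:markov} with Lemma~\ref{lem:compare}, using $E$ for the pair
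$(j,k)$ and $\types$ for the pair $(k,j)$:
\[
D_{jk}\lesssim F(E)-F(A_j)-F(\bar A_k),\qquad
D_{kj}\lesssim F(\types)-F(A_k)-F(\bar A_j).
\]
Adding these and applying~\eqref{eq:cross} gives
\begin{equation}\label{eq:key}
2\Delta+\big(F(\types)-F(E)\big)+g(A_j)+g(A_k)\lesssim0 .
\end{equation}
All four terms on the left are $\gtrsim0$, so each is $\lesssim0$. In particular
$\Delta\lesssim0$, and it remains to bound the level $m$.

Every index in $J$ belongs to a pair of distinct indices, since $|J|\geqslant2$.
Thus $g(A_l)=g(\bar A_l)\lesssim0$ for all $l\in J$. A $J$-cell $B$ is an
intersection of at most $R$ of the sets $A_l$ and $\bar A_l$ with $l\in J$. So
$g(B)\lesssim0$ by~\eqref{eq:cut}.

Take the pair $(j,k)$ that attains $\Gamma$. The complement of $A_j\cup\bar A_k$ is
the union of the $J$-cells with entry $0$ at $j$ and entry $1$ at $k$. Each such
cell $B$ is mixed, so by Observation~\ref{obs:cells} the set $\bar B$ is admissible
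for $(j,k)$. Now~\eqref{eq:key} gives $F(\types)-F(\bar B)\lesssim0$, and hence
\[
F(B)=g(B)+F(\types)-F(\bar B)\lesssim0 .
\]
There are at most $2^R$ such cells. By~\eqref{eq:missed} with $E=\types$, and
by~\eqref{eq:submod},
\[
\Gamma\lesssim F(\types)-F(A_j\cup\bar A_k)\lesssim\sum_B F(B)\lesssim0 .
\]

We have found a constant $C_1=C_1(L)\geqslant1$, independent of $Q$, such that both
$\Delta$ and $\Gamma$ are at most $C_1(m+\log K)$. Choose $Q=4C_1$.
Then~\eqref{eq:level} gives $m\leqslant m_0+1+\frac12(m+\log K)$, that is,
$m\leqslant2m_0+2+\log K$. Therefore
\[
\Delta\leqslant C_1(2m_0+2+2\log K)\leqslant C_1(2m_0+2)\log(2K).\qedhere
\]
\end{proof}

\section{Hypercontractivity of Light Codewords}

We now pass from information to norms. The correspondence between multilinear
inequalities and entropy inequalities is well known~\cite{CCE}. For an extremal
triple of functions it holds pointwise, which is the form required by
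Lemma~\ref{lem:cover}.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Take $Q$ and $C$ from Lemma~\ref{lem:cover}, and let
$\Lambda=\{y\in\code:|y|\leqslant L\tau n\}$. Let $K^*$ be the maximum of
\[
\sum_{\substack{x,y,z\in\Lambda\\x+y+z=0}}\alpha(x)\beta(y)\gamma(z)
\]
over nonnegative vectors $\alpha,\beta,\gamma$ indexed by $\Lambda$, each of
Euclidean length $1$. The maximum is attained, and $K^*\geqslant1$ because
$0\in\Lambda$.

Fix a maximiser. Choose a triple $(X,Y,Z)\in\Lambda^3$ with sum zero, giving
$(x,y,z)$ the probability $\alpha(x)\beta(y)\gamma(z)/K^*$. The vector $\alpha$
maximises a linear form with nonnegative coefficients. By the equality case of the
Cauchy--Schwarz inequality, the vector of these coefficients is $K^*\alpha$. Thus
$\Pr[X=x]=\alpha(x)^2$, and in the same way $\Pr[Y=y]=\beta(y)^2$ and
$\Pr[Z=z]=\gamma(z)^2$. So at every outcome
\[
h(X,Y,Z)=\log K^*+\tfrac12\big(h(X)+h(Y)+h(Z)\big).
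\]
Any two of the three words determine the third. It follows that
\[
h(Y\mid X)+h(Y\mid Z)-h(Y)=2h(X,Y,Z)-h(X)-h(Y)-h(Z)=2\log K^* .
\]
Moreover $Y=X+Z\subseteq X\cup Z$. Lemma~\ref{lem:cover} applies and gives
$K^*\leqslant(2K)^C$.

Let $f$ be as in the theorem. The Fourier coefficients of both $f$ and $f^2$ are
supported on $\Lambda$. By Parseval's identity and the definition of $K^*$,
\[
\|f^2\|_2^2=\sum_{x+y+z=0}\widehat f(x)\,\widehat f(y)\,\widehat{f^2}(z)
\leqslant K^*\|f\|_2^2\,\|f^2\|_2 .
\]
Hence $\|f\|_4^2=\|f^2\|_2\leqslant(2K)^C\|f\|_2^2$.
\end{proof}

\section{Stronger Result for Bounded Degree}

We use one published result. For every $\eps>0$ there is an integer $d$ such that,
for every large even $D$, one can construct in polynomial time a $d$-regular graph
on $D$ vertices whose nontrivial eigenvalues have absolute value at most
$\eps$~\cite{Alon}.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
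Let $G$ be the graph from the proof of Theorem~\ref{thm:main}, with $N$ vertices
and generators $g_1,\dots,g_D$, where $D=(2n)^T$. Let $W$ be an expander on $[D]$
as above, and let $W_0$ be the $D\times D$ matrix with all entries $1/D$. Then
$\|W-W_0\|\leqslant\eps$ in the operator norm. Let $\Pi$ be the matrix of the
involution $(x,s)\mapsto(x+g_s,s)$ of $V\times[D]$. The zig-zag product
\[
G'=(I\otimes W)\,\Pi\,(I\otimes W)
\]
is an undirected $d^2$-regular graph. It has $N'=ND$ vertices, and
$N'\leqslant N^2$ for large $n$. Since
$(I\otimes W_0)\,\Pi\,(I\otimes W_0)=G\otimes W_0$, we have
\[
\|G'-G\otimes W_0\|\leqslant2\eps .
\]

The spectrum of $G\otimes W_0$ contains that of $G$. By Weyl's inequality, $G'$ has
at least $N^c\geqslant(N')^{c/2}$ eigenvalues that are at least $1-3\eps$.

Let $S$ be a set of $\mu N'$ vertices with $0<\mu\leqslant\delta$. Let $\varphi(x)$
be the fraction of $\{x\}\times[D]$ that lies in $S$. By~\eqref{eq:stay},
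\[
\langle1_S,G'1_S\rangle\leqslant\langle\varphi,G\varphi\rangle+2\eps\mu
\leqslant3\eps\mu .
\]
Thus $\Phi(S)\geqslant1-3\eps$. Starting from $\eps/3$ in place of $\eps$ completes
the proof.
\end{proof}

\section{Conclusion}

Several questions remain. The first is the dependence of the exponent on $\eps$.
Our $c$ is the reciprocal of an iterated exponential in $1/\eps$, while the upper
bound of~\cite{ABS} is linear in $\eps$. A sharper form of Lemma~\ref{lem:cover}
would help. Still, our choice of code needs $\log(1/\tau)$ to be large compared
with $L$, so an exponent polynomial in $\eps$ seems to call for a different
construction.

Second, the short code also serves as a gadget in reductions, because it satisfies
an invariance principle~\cite{Short}. It would be useful to know whether a version
of our graphs does too, with the light codewords in the role of dictators. That
could give gadgets of size polynomial in the alphabet.

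Finally, the Small Set Expansion Hypothesis itself is still open. Our graphs show
that no-instances can have as large a top eigenspace as the hypothesis requires.
What is missing is a way to hide a small non-expanding set in such a space so that
finding it is NP-hard.

\end{document}
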